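\documentclass[11pt,twoside]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}

\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\X}{{\bf X}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Int}{Int}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\h}{{\mathfrak h}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\liea}{{\mathfrak a}}
\newcommand{\lien}{{\mathfrak n}}
\newcommand{\lieu}{{\mathfrak u}}
\newcommand{\tM}{\widetilde M}

\newenvironment{Pf}{\medskip \noindent {\bf Proof: }}{$\diamondsuit$ \medskip}

\begin{document}

\title[Lattices and parabolic geometries]{Actions of lattices on compact parabolic geometries}
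\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider discrete groups of automorphisms of compact parabolic geometries. If a lattice in a semisimple Lie group $H$ acts discretely on a compact geometry modeled on a flag manifold $G/P$, we show that the real rank of $H$ is at most that of $G$. When the ranks agree and the geometry is regular, the manifold is a quotient of the universal cover of $G/P$, with relatively compact holonomy. The lattice may be nonuniform or reducible. We also prove the bound on the degree of nilpotent automorphism groups conjectured by Bader, Frances, and Melnick.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a real semisimple Lie group and $P$ a parabolic subgroup. A \emph{parabolic geometry} on a manifold $M$ is a Cartan geometry modeled on the flag manifold $\X = G/P$. Examples are conformal structures of any signature, projective structures, nondegenerate CR structures, and almost quaternionic structures. The Cartan connections attached to these structures satisfy a curvature condition called \emph{regularity}. Throughout, $M$ is smooth, compact, and connected, and $\Aut M$ is its Lie group of automorphisms. Precise conventions are in section \ref{sec.background}.

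One expects $\X$ to be characterized, up to covers, by having a large automorphism group. In real rank one, noncompactness is enough, by the theorem of Ferrand and Obata and its extension in \cite{frances.rankone}. In higher rank, the expectation has been confirmed for \emph{connected} groups. Building on \cite{zimmer.rank}, \cite{bn}, and \cite{fz}, Bader, Frances, and Melnick proved that a connected $H < \Aut M$ satisfies $\rk \Ad H \leq \rk G$, and that in case of equality a regular $M$ is a quotient of the universal cover $\widetilde{\X}$ \cite[1.3, 1.5]{bfm}. Their method relies on the Lie algebra of $H$, and they point out that it says nothing about discrete groups.

The Zimmer program predicts the same behavior for lattices. A lattice, however, provides no Killing fields, and a parabolic geometry carries no natural finite measure to which cocycle superrigidity could be applied. The advances on Zimmer's conjecture, such as \cite{bfh}, require $\dim M$ to be small compared with the acting group, whereas the dimension of $\X$ is not bounded in terms of $\rk G$.

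The closest results are due to Pecastaing, and concern \emph{uniform} lattices in \emph{simple} groups of higher rank. For conformal structures, he proved the rank bound, and flatness in case of equality \cite{pec1}. In \cite{pec2} he obtained the global conclusion for projective structures and for conformal structures of type $(p,q)$ with $p,q \geq 2$. That proof uses an explicit description of the intersections of affine charts in $\widetilde{\X}$, and it leaves the Lorentzian case open.

Here the problem is solved for all lattices and all regular parabolic geometries. Let $H$ be a connected semisimple Lie group with finite center and no compact factors. A group $\Gamma$ \emph{acts discretely} on $M$ if it acts through a homomorphism $\Gamma \to \Aut M$ with finite kernel and discrete image. The first theorem holds for all Cartan geometries of algebraic type (see section \ref{sec.cartan}); in the parabolic case, $\rk P = \rk G$.

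\begin{thm}
\label{thm.bound}
If a lattice in $H$ acts discretely on a compact Cartan geometry of algebraic type modeled on $(\g,P)$, then $\rk H \leq \rk P$.
\end{thm}

The main result is the description of the equality case. Write $G = KAN$ for an Iwasawa decomposition, and $Z_K(A)$ for the centralizer of $A$ in $K$.

\begin{thm}
\label{thm.rigidity}
Let $M$ be a compact regular parabolic geometry modeled on $\X = G/P$, on which a lattice in $H$ acts discretely. If $\rk H = \rk G$, then $M$ is isomorphic to $\Pi \backslash \widetilde{\X}$, where the image $\Phi$ of $\Pi$ in $G$ lies in the compact group $Z_K(A)$. Moreover, $\Aut M$ has finitely many components, and its Lie algebra is the centralizer of $\Phi$ in $\g$.
\end{thm}

A subgroup of finite index in the lattice thus acts through a connected group locally isomorphic to a subgroup of $G$. The hypothesis on the rank cannot be weakened: $\mathrm{SL}(n,\Z)$ preserves the flat projective structure of the $n$-torus, which is incomplete, and here $\rk H = \rk G - 1$.

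When $H$ is simple of rank at least two, an action is discrete as soon as its image is not relatively compact (lemma \ref{lmm.discrete}). For instance, a compact Lorentzian manifold of dimension $n \geq 3$ with an unbounded conformal action of a lattice in such a group is conformal to a quotient of $(\R \times {\bf S}^{n-1}, -dt^2 \oplus g_{{\bf S}^{n-1}})$ by isometries. This is the case left open in \cite{pec2}. At the other extreme, the free group $F_2$ is a lattice in $\mathrm{PSL}(2,\R)$. Theorem \ref{thm.rigidity} therefore applies whenever $\Aut M$ contains a discrete product of $\rk G$ nonabelian free groups.

The paper \cite{bfm} leaves a second question about parabolic geometries. Denote by $d(L)$ the degree of nilpotence of a connected nilpotent group $L$, and by $n(P)$ the maximal degree of such a subgroup of $P$. For $L < \Aut M$, it is proved there that $d(L) \leq n(P)+1$, and conjectured that $d(L) \leq n(P)$ \cite[sec 1.2]{bfm}. Frances and Melnick treated conformal structures in \cite{fm}. We prove the conjecture in general.

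\begin{thm}
\label{thm.nilpotent}
Let $M$ be a compact parabolic geometry modeled on $G/P$, and let $L < \Aut M$ be a connected nilpotent Lie subgroup. Then $d(L) \leq n(P)$.
\end{thm}

The plan of the proof of theorems \ref{thm.bound} and \ref{thm.rigidity} resembles that of \cite{fm}. There an invariant measure for an amenable group produces, in \emph{every} closed invariant set, a point at which the group is constrained by $P$. When the resulting bound is attained, the holonomy at that point is forced, and the exponential map carries the corresponding dynamics from $\X$ to $M$. Flatness follows, and the global structure is found from a centralizer in $G$.

For lattices, the use of Lyapunov exponents over $H/\Gamma$, and of charts onto open Bruhat cells, comes from \cite{pec1} and \cite{pec2}. Gromov observed that the derivative cocycle of a rigid structure is a coarse embedding (\cite{gromov}; see also \cite{frances.coarse}). For uniform lattices and parabolic geometries, theorem \ref{thm.bound} can also be deduced from this observation and Bensaid's theorem on the monotonicity of rank \cite{bensaid}. There are two new ingredients. A counting argument takes the place of the embedding theorem of \cite{bfm}, and a uniform bound on the size of Bruhat cells in the universal cover of $M$ makes the lattice commute with $\pi_1(M)$.

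Section \ref{sec.background} gives background and constructs the cocycles we need. Section \ref{sec.bound} proves theorem \ref{thm.bound} in a more precise form, theorem \ref{thm.precise}, and ends with an outline of the proof of theorem \ref{thm.rigidity}. That proof occupies sections \ref{sec.flat} and \ref{sec.global}. Section \ref{sec.nilpotent}, on theorem \ref{thm.nilpotent}, is independent of sections \ref{sec.bound} to \ref{sec.global}.

\section{Cartan geometries, flag manifolds, and lattices}
\label{sec.background}

\subsection{Cartan geometries of algebraic type}
\label{sec.cartan}

A group $P < \GL(d,\R)$ is \emph{almost algebraic} if it is an open subgroup of a real algebraic group. By the Levi and Iwasawa decompositions, $P$ has a closed, cocompact, contractible subgroup
$$ S = A \ltimes N, $$
where $A$ is the identity component of a maximal split torus and $N$ is unipotent. By definition, $\rk P = \dim A$. We use a basis of $\R^d$ in which $A$ is diagonal and $N$ is upper triangular. With the operator norm, put
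$$ |p| = \log \max ( \|p\|, \|p^{-1}\| ). $$
This function is subadditive. If $p = au$ with $a \in A$ and $u \in N$, then the diagonal entries of $a$ are the eigenvalues of $p$, so $|a| \leq |p|$ and $|u| \leq 2|p|$.

A \emph{Cartan geometry} $(M,B,\omega)$ modeled on $(\g,P)$ consists of a principal $P$-bundle $\pi : B \to M$ and a $\g$-valued $1$-form $\omega$ on $B$. The form is an isomorphism on each tangent space, reproduces the generators of the $P$-action, and satisfies $R_p^*\omega = \Ad p^{-1} \circ \omega$ (see \cite[1.5]{cs}). We say the geometry is of \emph{algebraic type} if $P$ is almost algebraic and its representation on $\g$ is algebraic. The base may be a point. In that case $B = P$, and $\omega$ is the Maurer--Cartan form.

The group $\Aut M$ of bundle automorphisms preserving $\omega$ is a Lie group acting freely and properly on $B$ (see \cite[I.3.2]{kob}). Over a point, it is $P$ acting by left translations.

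For $b \in B$ and $Y \in \g$, let $\exp(b,Y)$ be the image of $b$ under the time-one flow of $\omega^{-1}(Y)$, when it is defined. The curvature $d\omega + \frac12[\omega,\omega]$ defines a function
$$ \kappa : B \to W = \Lambda^2(\g/\p)^* \otimes \g. $$
For $f \in \Aut M$ and $p \in P$,
\begin{equation}
\label{eq.equivariance}
\begin{aligned}
f.\exp(b,Y) &= \exp(f.b,Y), & \kappa(f.b) &= \kappa(b), \\
\exp(bp,Y) &= \exp(b,(\Ad p)Y)\,p, \qquad & \kappa(bp) &= p^{-1}.\kappa(b).
\end{aligned}
\end{equation}

\subsection{Geometry of $\X$}
\label{sec.flag}

Let $\g$ be a real semisimple Lie algebra, and $\p$ a parabolic subalgebra containing no nonzero ideal of $\g$. Let $\X$ be the set of conjugates of $\p$ under inner automorphisms, with base point $o = \p$. We take for $G$ any open subgroup of $\Aut \g$ preserving $\X$, and for $P$ the stabilizer of $o$. Then $G$ acts faithfully on the compact connected manifold $\X = G/P$, and $P < \GL(\g)$ is almost algebraic.

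Choose an Iwasawa decomposition $G = KAN$ with $AN < P$. The group $AN$ will serve as $S$. There is an element $E \in \liea$, with value $0$ or $1$ on each simple restricted root, such that $\p$ is the sum of the nonnegative eigenspaces of $\ad E$. Let $\lieu^-$ be the sum of the negative eigenspaces, and let $W^+$ be the sum of the positive eigenspaces of $E$ in $W$. A geometry modeled on $\X$ is \emph{regular} if $\kappa$ takes its values in $W^+$ \cite[3.1.8]{cs}.

The map $Y \mapsto e^Y.o$ is a diffeomorphism from $\lieu^-$ onto the open Bruhat cell $\Omega \subset \X$. Fix a $K$-invariant Riemannian metric on $\X$. The only information we need on the shape of $\Omega$ is the following.

\begin{lmm}
\label{lmm.fat}
For every $\epsilon > 0$ there is $\nu > 0$ such that, for all $g \in G$, the set $g.\Omega$ is a union of connected open sets of diameter less than $\epsilon$ and volume at least $\nu$.
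\end{lmm}

\begin{Pf}
Let $N^-$ be opposite to $N$. Since $G = KAN^-$ and $AN^-$ preserves $\Omega$, every $g.\Omega$ is the image of $\Omega$ under an isometry of $\X$. We may therefore take $g = 1$.

The sets $\X$ and $\Omega$ are semialgebraic subsets of a Grassmannian. Cover $\X$ by finitely many semialgebraic open sets $U_i$ of diameter less than $\epsilon$. Each $U_i \cap \Omega$ has finitely many connected components \cite[2.4.5]{bcr}, and these are open in $\X$. Let $\nu$ be the least of their volumes.
\end{Pf}

\subsection{Cocycles with values in lattices}
\label{sec.lattices}

Call a group \emph{basic} if it is a finite direct product of groups of the following two kinds:
\begin{itemize}
\item the free group $F_2$, to which we assign rank one;
\item an irreducible lattice in a connected semisimple group with finite center, no compact factors, and rank at least two, to which we assign that rank.
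\end{itemize}
The rank of the product is the sum of the ranks of its factors.

Basic groups are finitely generated, and they have finite center by the Borel density theorem. A subgroup of finite index in a basic group contains a basic group of the same rank. A lattice $\Gamma < H$ contains an almost direct product of irreducible lattices as a subgroup of finite index \cite[5.22]{rag}, and lattices of rank one contain $F_2$. Hence some basic group of rank $\rk H$ maps to $\Gamma$ with finite kernel. \emph{It therefore suffices to prove theorems \ref{thm.bound} and \ref{thm.rigidity} for basic groups.}

Let $\Z^r$ act ergodically on a standard probability space $(\Sigma,m)$, preserving $m$. A \emph{cocycle} with values in a finitely generated group $\Gamma$ is a measurable map $\beta : \Z^r \times \Sigma \to \Gamma$ with
$$ \beta(v+w,z) = \beta(v,w.z)\,\beta(w,z). $$

\begin{defn}
\label{def.spreading}
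The cocycle $\beta$ is \emph{spreading}, of rank $r$, if
\begin{enumerate}
\item for each $v$, the word length of $\beta(v,\cdot)$ is integrable;
\item for each $\epsilon > 0$ there are $\Sigma_0 \subset \Sigma$ with $m(\Sigma_0) > 1 - \epsilon$, and constants $C, \eta > 0$, such that for all $v \in \Z^r$ and $\gamma \in \Gamma$,
$$ m \{ z \in \Sigma_0 \ : \ v.z \in \Sigma_0,\ \beta(v,z) = \gamma \} \leq C e^{-\eta \|v\|}. $$
\end{enumerate}
\end{defn}

\begin{propn}
\label{prop.spreading}
A basic group of rank $r$ admits a spreading cocycle of rank $r$.
\end{propn}

\begin{Pf}
The product of spreading cocycles of ranks $r_1$ and $r_2$ is spreading of rank $r_1+r_2$, so we treat a single factor.

For $F_2 = \langle s,t \rangle$, take the shift on $\Sigma = \{s,t\}^{\Z}$ with the uniform Bernoulli measure, and put $\beta(1,z) = z_0$. Distinct positive words are distinct elements of $F_2$. Each value of $\beta(v,\cdot)$ is thus taken on a set of measure $2^{-|v|}$.

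Now let $\Gamma < H$ be an irreducible lattice, with $\rk H = r \geq 2$. Let $\Sigma \subset H$ be a Borel fundamental domain for $H/\Gamma$, and let $m$ be the Haar measure with $m(\Sigma) = 1$. The equation $hz = (h.z)\,\beta(h,z)$ defines an action of $H$ on $\Sigma$ and a cocycle with values in $\Gamma$. The domain can be chosen so that the word length of $\beta(h,\cdot)$ is integrable for each $h \in H$. This is clear if $\Gamma$ is uniform, and otherwise it is proved in \cite[sec 2]{shalom}, using \cite{lmr}. View $\Z^r$ as a lattice in a Cartan subspace of $\h$, acting by $v \mapsto e^v$. This action is ergodic by Moore's theorem \cite[2.2.6]{zimmer.book}.

To check (2), let $\Sigma_0 = \Sigma \cap Q$, where $Q \subset H$ is a large compact set. The set to be measured is contained in
$$ Q' = Q \cap e^{-v} Q \gamma. $$
Because the roots span the dual of the Cartan subspace, there is $\eta > 0$ such that every $v$ has $\alpha(v) \geq \eta\|v\|$ for some root $\alpha$. Let $Y \in \h_\alpha$ be a unit vector. There is $R > 0$, depending only on $Q$, such that $e^{sY} \in QQ^{-1}$ implies $|s| \leq R$. If $z$ and $e^{sY}z$ both belong to $Q'$, then
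$$ \exp ( s e^{\alpha(v)} Y ) = (e^v e^{sY} z)(e^v z)^{-1} \in QQ^{-1}, $$
so $|s| \leq s_0 = R e^{-\alpha(v)}$. The translates $e^{2js_0Y}Q'$, for integers $0 \leq j \leq e^{\alpha(v)}$, are therefore disjoint. They lie in a compact set independent of $v$ and $\gamma$. Hence $m(Q') \leq C e^{-\alpha(v)}$.
\end{Pf}

The next lemma justifies a remark in the introduction. It is not used in the proofs of the theorems.

\begin{lmm}
\label{lmm.discrete}
Let $H$ be simple of rank at least two, and let $\Gamma < H$ be a lattice. A homomorphism from $\Gamma$ to a Lie group either has relatively compact image, or has finite kernel and discrete image.
\end{lmm}

\begin{Pf}
We use two consequences of the theorems of Margulis \cite{margulis}. A normal subgroup of a lattice in $H$ is finite or has finite index, and a real linear representation of such a lattice is bounded or proper.

We may assume the kernel is finite. Let $L$ be the closure of the image, and suppose $L^0 \neq 1$. The preimage $\Gamma_0$ of $L^0$ is infinite and normal, so it has finite index. Its image in $L^0$ is dense. The adjoint representation of $\Gamma_0$ on the Lie algebra of $L$ is thus not proper, and must be bounded. Then $L^0$ is the product of a compact group and a vector group. The vector group is trivial, because $\Gamma_0$ has finite abelianization. So $L$ is compact.
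\end{Pf}

\section{General rank bound: proof of theorem \ref{thm.bound}}
\label{sec.bound}

In this section $(M,B,\omega)$ is a compact Cartan geometry of algebraic type, and $\Gamma$ is a basic group of rank $r$ acting discretely on it. The bundle $B \to B/S$ has compact base and contractible fiber. Fix a continuous section, with compact image $B_0 \subset B$. For $\gamma \in \Gamma$ and $b \in B_0$, write
$$ \gamma.b = (\gamma * b)\, p(\gamma,b), \qquad \gamma * b \in B_0, \quad p(\gamma,b) \in S. $$
Then $*$ is a continuous action of $\Gamma$ on $B_0$, and
$$ p(\gamma'\gamma,b) = p(\gamma',\gamma * b)\, p(\gamma,b). $$
In particular, $|p(\gamma,b)|$ is at most a constant times the word length of $\gamma$.

Theorem \ref{thm.bound} follows from the injectivity of $\lambda$ in the statement below. The remaining conclusions are needed for theorem \ref{thm.rigidity}.

\begin{thm}
\label{thm.precise}
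Let $F \subset M$ be nonempty, closed, and $\Gamma$-invariant. There are $b \in B_0 \cap \pi^{-1}(F)$ and an injective linear map $\lambda : \R^r \to \liea$ with the following property. For every $v \in \Z^r$ there is a sequence $\gamma_n \in \Gamma$ with
$$ \gamma_n.b = b_n a_n u_n, \qquad b_n \in B_0, \quad a_n \in A, \quad u_n \in N, $$
such that
\begin{enumerate}
\item $\log a_n = n\lambda(v) + o(n)$;
\item $u_{n+1} = (a_n^{-1} w_n a_n)\, u_n$, where $w_n \in N$ and $|w_n| = o(n)$.
\end{enumerate}
\end{thm}

\subsection{Counting automorphisms}

For $t \geq 0$, let
$$ \Gamma_t = \{ \gamma \in \Gamma \ : \ |p(\gamma,b)| \leq t \ \mbox{for some} \ b \in B_0 \}. $$

\begin{lmm}
\label{lmm.count}
There is $C_0 > 0$ such that $\Gamma_t$ has at most $C_0e^{C_0t}$ elements, for all $t \geq 0$.
\end{lmm}

\begin{Pf}
An inner product on $\g$ defines, via $\omega$, a $\Gamma$-invariant Riemannian metric on $B$. Right translation by $p^{-1}$ multiplies lengths by at most $\|\Ad p\|$. Because the representation is algebraic, $\|\Ad p\| \leq Ce^{C|p|}$ for some $C$. Choose $\epsilon > 0$ such that the closed $\epsilon$-neighborhood $B_1$ of $B_0$ is compact. The set
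$$ B_2 = B_1 \cdot \{ q \in S \ : \ \|q - 1\| \leq 1/2 \} $$
is compact as well.

Let $\{b_j\}$ be an $\epsilon C^{-1}e^{-Ct}$-dense subset of $B_0$. Let $\{p_k\}$ be a subset of $\{ p \in S : |p| \leq t \}$ which is $e^{-t}/2$-dense for the operator norm. Both can be chosen of cardinality at most exponential in $t$.

Let $\gamma \in \Gamma_t$, so that $\gamma.b\,p^{-1} \in B_0$ for some $b \in B_0$ and $p \in S$ with $|p| \leq t$. Choose $b_j$ near $b$ and $p_k$ near $p$. Then $\gamma.b_j\,p^{-1} \in B_1$ and $\|pp_k^{-1} - 1\| \leq 1/2$, so
$$ \gamma.b_j\,p_k^{-1} \in B_2. $$
If $\gamma$ and $\gamma'$ give the same pair $(j,k)$, then $\gamma'\gamma^{-1}.B_2$ meets $B_2$. Since $\Gamma$ acts properly on $B$, the element $\gamma'\gamma^{-1}$ lies in a finite set independent of $t$.
\end{Pf}

\subsection{Proof of theorem \ref{thm.precise}}

Let $\beta$ be a spreading cocycle of rank $r$ with values in $\Gamma$, and put $F_0 = B_0 \cap \pi^{-1}(F)$. For $y = (z,b) \in \Sigma \times F_0$ and $v \in \Z^r$, define
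$$ v.y = (v.z,\ \beta(v,z) * b), \qquad c(v,y) = p(\beta(v,z),b). $$
This is an action of $\Z^r$, and $c$ is a cocycle with values in $S$.

\subsubsection{An invariant measure}
The probability measures on $\Sigma \times F_0$ projecting to $m$ form a nonempty, convex, weak-$*$ compact subset of the dual of $L^1(\Sigma, C(F_0))$. The group $\Z^r$ acts on this set by continuous affine maps. By the Markov--Kakutani and Krein--Milman theorems, the set of fixed points has an extreme point $\mu$.

Because $m$ is ergodic, the normalized restriction of $\mu$ to an invariant set of positive measure again projects to $m$. Extremality then implies that $\mu$ is ergodic. By (1) of definition \ref{def.spreading}, each $|c(v,\cdot)|$ is $\mu$-integrable.

\subsubsection{Definition of $\lambda$}
Let $f(v,y) \in \liea$ be the logarithm of the $A$-component of $c(v,y)$. It is an integrable additive cocycle, so
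$$ \lambda(v) = \int f(v,y)\, d\mu(y) $$
is additive in $v$. Extend $\lambda$ linearly to $\R^r$.

By Birkhoff's theorem, $f(nv,y)/n$ converges almost everywhere, and every integrable function $\psi$ satisfies $\psi((nv).y) = o(n)$ almost everywhere. The identity
$$ f(nv,w.y) - f(nv,y) = f(w,(nv).y) - f(w,y) $$
shows that the limit is invariant under all of $\Z^r$. It is thus constant, equal to $\lambda(v)$.

For $y = (z,b)$, put $\gamma_n = \beta(nv,z)$, and write
$$ c(nv,y) = a_nu_n, \qquad c(v,(nv).y) = a_n'w_n $$
according to $S = AN$. The cocycle identity gives $a_{n+1} = a_n'a_n$ and $u_{n+1} = (a_n^{-1}w_na_n)u_n$. Moreover, $|w_n| \leq 2|c(v,(nv).y)| = o(n)$. So (1) and (2) hold for almost every $y$ and all $v \in \Z^r$.

\subsubsection{Injectivity of $\lambda$}
By (1) and (2), $u_n$ is a product of $n$ matrices $1 + X_k$, where the $X_k$ are strictly upper triangular, with norm at most
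$$ R_n = \exp \big( 2n\|\lambda(v)\| + o(n) \big). $$
Any product of $d$ strictly upper triangular $d \times d$ matrices vanishes. Expanding the product, and taking $R_n \geq 1$, gives $\|u_n\| \leq d\,(nR_n)^d$. The same reasoning applies to $u_n^{-1}$. Hence, almost everywhere,
\begin{equation}
\label{eq.growth}
|c(nv,y)| \leq (2d+1)\, n \|\lambda(v)\| + o(n).
\end{equation}

Take $\Sigma_0$, $C$, and $\eta$ as in definition \ref{def.spreading}, with $\epsilon = 1/8$. Fix $v \in \Z^r$ and $t > (2d+1)\|\lambda(v)\|$. By (\ref{eq.growth}), for large $n$ the conditions
$$ z \in \Sigma_0, \qquad (nv).z \in \Sigma_0, \qquad |c(nv,y)| \leq nt $$
hold simultaneously on a set of $\mu$-measure at least $1/2$. The last one implies $\beta(nv,z) \in \Gamma_{nt}$. Because $\mu$ projects to $m$, lemma \ref{lmm.count} and the spreading property give
$$ \tfrac12 \leq C_0e^{C_0nt} \cdot Ce^{-\eta n\|v\|}. $$
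Letting $n \to \infty$ yields $\eta\|v\| \leq C_0t$. Therefore
$$ \eta\|v\| \leq (2d+1)\,C_0\,\|\lambda(v)\| $$
for all $v \in \Z^r$. By homogeneity and continuity this inequality holds on $\R^r$, so $\lambda$ is injective. $\diamondsuit$

\subsection{Outline of the proof of theorem \ref{thm.rigidity}}

If $r = \rk G$, then $\lambda$ is onto, and the direction of $\lambda(v)$ can be chosen almost at will. In section \ref{sec.flat} we choose it close to that of $E$. The sequence $\gamma_n$ then contracts a neighborhood of a point of $F$, and regularity makes this neighborhood flat. Since $F$ is arbitrary, $M$ is flat.

In section \ref{sec.global}, running the contraction backwards covers $M$ by embedded copies of $\Omega$. These lift to sets of uniformly bounded diameter in the universal cover $\tM$. It follows that a subgroup of finite index in $\Gamma$ has lifts commuting with $\pi_1(M)$, as a connected group would. A second application of theorem \ref{thm.precise}, to the centralizer of the holonomy group, shows that the holonomy is relatively compact. Completeness is then immediate.

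\section{Maximal rank implies flatness}
\label{sec.flat}

In this section and the next, $(M,B,\omega)$ is a compact regular parabolic geometry, and $\Gamma$ is a basic group of rank $r = \rk G$ acting discretely on it.

\subsection{Contracting sequences}

\begin{propn}
\label{prop.contraction}
Let $F \subset M$ be nonempty, closed, and $\Gamma$-invariant. There are $b \in \pi^{-1}(F)$ and $\gamma_n \in \Gamma$ with
$$ \gamma_n.b = b_na_nu_n, \qquad b_n \in B_0, \quad a_n \in A, \quad u_n \in N, $$
such that $u_n \to 1$, $\Ad a_n \to 0$ on $\lieu^-$, and $a_n^{-1} \to 0$ on $W^+$.
\end{propn}

\begin{Pf}
Let $\mathcal{C} \subset \liea$ be the open cone on which all positive roots and all weights of $W^+$ are positive. It contains $E + Y$ for every small $Y$ in the open Weyl chamber, so it is nonempty. The map $\lambda$ of theorem \ref{thm.precise} is now an isomorphism. Hence $\lambda(v) \in \mathcal{C}$ for some $v \in \Z^r$.

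Consider the corresponding sequence $\gamma_n$. The assertions on $a_n$ follow from (1) of that theorem. Next, $\|\log w_n\| \leq e^{o(n)}$, while $\Ad a_n^{-1}$ contracts $\lien$ exponentially. Thus $a_n^{-1}w_na_n \to 1$ exponentially fast, and by (2) the sequence $u_n$ has a limit $u \in N$. Replace $b$ by $bu^{-1}$ and $u_n$ by $u_nu^{-1}$.
\end{Pf}

\subsection{Vanishing of the curvature}

The passage from contraction to flatness is the familiar one of \cite{frances.rankone} and \cite{bfm}.

\begin{propn}
\label{prop.flat}
The curvature $\kappa$ vanishes identically.
\end{propn}

\begin{Pf}
Suppose not. Apply proposition \ref{prop.contraction} to the closure $F$ of the set of points of $M$ over which $\kappa \neq 0$. For $Y \in \lieu^-$ small, (\ref{eq.equivariance}) gives
$$ \gamma_n.\exp(bu_n^{-1},Y) = \exp(b_n,(\Ad a_n)Y)\,a_n, $$
and so
$$ \kappa\big(\exp(bu_n^{-1},Y)\big) = a_n^{-1}.\kappa\big(\exp(b_n,(\Ad a_n)Y)\big). $$
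The points $\exp(b_n,(\Ad a_n)Y)$ stay in a compact set, and $\kappa$ has values in $W^+$. The right side therefore tends to $0$. The left side tends to $\kappa(\exp(b,Y))$. As $Y$ varies, $\pi(\exp(b,Y))$ fills a neighborhood of $\pi(b)$. This contradicts $\pi(b) \in F$.
\end{Pf}

\section{End of the proof of theorem \ref{thm.rigidity}: completeness of $M$}
\label{sec.global}

By proposition \ref{prop.flat}, $M$ has a $(G,\X)$-structure (see \cite[1.5.2]{cs}). A point $b \in B$ corresponds to a germ of local isomorphism $\varphi_b : (\X,o) \to (M,\pi(b))$, with
$$ \varphi_{f.bp} = f \circ \varphi_b \circ p \qquad \mbox{for} \ f \in \Aut M,\ p \in P. $$
Two local isomorphisms on a connected open set coincide if they have the same germ at one point. Write $D(s)$ for the open ball of radius $s$ about $o$ in $\X$. Because $B_0$ is compact, there is $\epsilon > 0$ such that every $\varphi_b$ with $b \in B_0$ is defined and injective on $D(3\epsilon)$. We take $3\epsilon$ smaller than the injectivity radius of $\X$.

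Let $\Pi = \pi_1(M)$ act on $\tM$. There are a developing map $\delta : \tM \to \X$ and a homomorphism $\rho : \Aut \tM \to G$ with $\delta \circ \tilde f = \rho(\tilde f) \circ \delta$. The holonomy group is $\Phi = \rho(\Pi)$.

Lift a Riemannian metric from $M$ to $\tM$, and fix $x_0 \in \tM$. Call a set of lifts of automorphisms of $M$ \emph{short} if it moves $x_0$ a bounded distance. Since $M$ is compact, some short set contains a lift of every automorphism.

The pullback of $B$ to $\tM$ is $\{ (x,g) \in \tM \times G : \delta(x) = g.o \}$, on which $\tilde f$ acts by $(\tilde f,\rho(\tilde f))$. Properness of the action of $\Aut M$ on $B$ thus gives the following.

\begin{fact}
\label{fact.compact}
A short set of lifts whose image under $\rho$ is relatively compact projects to a relatively compact subset of $\Aut M$.
\end{fact}

\subsection{Covering $M$ by cells}

A \emph{cell} of $M$ is the image of an injective local isomorphism $\Omega \to M$. These are the maximal charts of \cite{pec2}, where the next proposition is proved for projective and conformal structures. Automorphisms carry cells to cells.

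\begin{propn}
\label{prop.cover}
The cells cover $M$.
\end{propn}

\begin{Pf}
Otherwise, apply proposition \ref{prop.contraction} to the complement $F$ of their union. Let
$$ \Omega_k = \{ e^Y.o \ : \ Y \in \lieu^-,\ \|Y\| < k \}. $$
Given $k$, for large $n$ we have $u_n.\Omega_k \subset \Omega_{k+1}$ and $a_n.\Omega_{k+1} \subset D(3\epsilon)$. Then
$$ \gamma_n^{-1} \circ \varphi_{b_n} \circ a_nu_n $$
is an injective local isomorphism on $\Omega_k$, whose germ at $o$ is $\varphi_b$. These maps agree on their common domains. They define a cell containing $\pi(b) \in F$, a contradiction.
\end{Pf}

\subsection{Cells in the universal cover}

A cell is simply connected, so it lifts homeomorphically to $\tM$. For the models considered in \cite{pec2}, Pecastaing showed by counting disjoint intersections that each lift is relatively compact. We need a uniform statement, valid for every $\X$.

\begin{propn}
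\label{prop.diameter}
There is $R > 0$ such that every lift of every cell has diameter at most $R$.
\end{propn}

\begin{Pf}
Choose $\varphi_1, \ldots, \varphi_k$ among the restrictions to $D(2\epsilon)$ of the maps $\varphi_b$, $b \in B_0$, such that the sets $\varphi_i(D(\epsilon))$ cover $M$. There is $R_0$ such that every lift $D(2\epsilon) \to \tM$ of one of the $\varphi_i$ has image of diameter at most $R_0$. Let $\nu$ be given by lemma \ref{lmm.fat} for this $\epsilon$.

Let $\iota : \Omega \to M$ define a cell $O$. Suppose $y \in D(\epsilon)$ and $\varphi_i(y) \in O$. There is $g \in G$ such that $y \in g.\Omega$ and $\varphi_i = \iota \circ g^{-1}$ near $y$. By lemma \ref{lmm.fat}, $y$ lies in a connected open set $V \subset g.\Omega$ of diameter less than $\epsilon$ and volume at least $\nu$. Then $V \subset D(2\epsilon)$. Both $\varphi_i$ and $\iota \circ g^{-1}$ are defined on $V$, so they agree there, and $V \subset \varphi_i^{-1}(O)$.

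Thus each component of $\varphi_i^{-1}(O)$ meeting $D(\epsilon)$ has volume at least $\nu$. Counting over all $i$, there are at most $k_0 = k \operatorname{vol}(\X)/\nu$ such components, and their images cover $O$.

Let $\sigma : O \to \tM$ be a continuous section. On each of these components, $\sigma \circ \varphi_i$ agrees with a lift of $\varphi_i$, by connectedness. The connected set $\sigma(O)$ is therefore a union of at most $k_0$ open sets of diameter at most $R_0$. Take $R = k_0R_0$.
\end{Pf}

\subsection{The action on the fundamental group}

\begin{lmm}
\label{lmm.short}
The inverse of a short set is short, and so is the product of two short sets.
\end{lmm}

\begin{Pf}
By proposition \ref{prop.cover} and compactness, there is $s > 0$ such that every path of length at most $s$ in $M$ lies in a cell. Its image under any automorphism also lies in a cell. Cut a minimizing geodesic of $\tM$ into such paths, and apply proposition \ref{prop.diameter}. We obtain
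$$ \operatorname{dist}(\tilde f.x,\tilde f.x') \leq \frac{R}{s} \operatorname{dist}(x,x') + R $$
for all $x,x' \in \tM$ and every lift $\tilde f$ of every automorphism. Apply this inequality to $\tilde f^{-1}$ and the points $x_0$, $\tilde f.x_0$ for the first assertion. For the second, apply it to $\tilde f_1$ and the points $x_0$, $\tilde f_2.x_0$.
\end{Pf}

\begin{propn}
\label{prop.commute}
There is a subgroup $\Aut' M$ of finite index in $\Aut M$ such that each $f \in \Aut' M$ has a lift $\hat f$ commuting with $\Pi$. These lifts can be chosen to form a short set.
\end{propn}

\begin{Pf}
Choose a short set containing a lift $\tilde f$ of each $f \in \Aut M$. For fixed $\alpha \in \Pi$, the conjugates $\tilde f\alpha\tilde f^{-1}$ form a short subset of $\Pi$, by lemma \ref{lmm.short}. Such a subset is finite. Since $\Pi$ is finitely generated, the $\tilde f$ induce only finitely many automorphisms of $\Pi$. The homomorphism $\Aut M \to \operatorname{Out} \Pi$ thus has finite image. Let $\Aut' M$ be its kernel.

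There are $\alpha_1, \ldots, \alpha_l \in \Pi$ such that, for every $f \in \Aut' M$, the lift $\tilde f$ acts on $\Pi$ as conjugation by some $\alpha_j$. Put $\hat f = \alpha_j^{-1}\tilde f$.
\end{Pf}

Replacing $\Gamma$ by a basic subgroup of the same rank, we assume from now on that it acts through $\Aut' M$.

\subsection{About the centralizer of $\Phi$}

Let $J$ be the centralizer of $\Phi$ in $G$, an almost algebraic group. Let $\mathcal{J}$ be its linear span in $\operatorname{End} \g$, and let
$$ \Int : J \to \GL(\mathcal{J}) $$
be the action by conjugation. The image $\bar J$ is almost algebraic.

For $\gamma \in \Gamma$ we have $\rho(\hat\gamma) \in J$. Two lifts of $\gamma$ differ by an element of $\Pi$, and $\Phi$ commutes with $\mathcal{J}$. Therefore
$$ \tau : \Gamma \to \bar J, \qquad \tau(\gamma) = \Int \rho(\hat\gamma), $$
is a homomorphism.

\begin{lmm}
\label{lmm.proper}
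The homomorphism $\tau$ has finite kernel and discrete image.
\end{lmm}

\begin{Pf}
Let $\Delta \subset \Gamma$ be such that $\tau(\Delta)$ is relatively compact. We must show that $\Delta$ is finite. Fix $s \in \Gamma$. By lemma \ref{lmm.short}, the lifts $\hat\gamma\hat s\hat\gamma^{-1}$, for $\gamma \in \Delta$, form a short set. The matrices
$$ \rho(\hat\gamma\hat s\hat\gamma^{-1})^{\pm1} = \tau(\gamma)\big(\rho(\hat s)^{\pm1}\big) $$
are bounded, so they lie in a compact subset of $G$. By fact \ref{fact.compact} and discreteness of the action, $\gamma s\gamma^{-1}$ takes finitely many values as $\gamma$ ranges over $\Delta$.

Apply this to each $s$ in a finite generating set. It follows that $\Delta$ meets finitely many cosets of the center of $\Gamma$, which is finite.
\end{Pf}

\begin{propn}
\label{prop.holonomy}
The group $\Phi$ is conjugate in $G$ to a subgroup of $Z_K(A)$.
\end{propn}

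\begin{Pf}
Let $A_J$ be the identity component of a maximal split torus of $J$. After composing $\delta$ with an element of $G$, we have $A_J \subset A$. By lemma \ref{lmm.proper}, $\Gamma$ acts discretely on the Cartan geometry over a point with bundle $\bar J$. Theorem \ref{thm.precise} gives
$$ \dim A = r \leq \rk \bar J = \dim \Int(A_J) \leq \dim A_J. $$
Hence $A_J = A$, and the kernel of $\Int$ on $A$ is discrete. This kernel is also connected, because $A$ acts on $\mathcal{J}$ by positive characters. So $\Int$ is injective on $A$.

Let $\phi \in \Phi$. It commutes with $A \subset J$, so $\phi = ka$ with $k \in Z_K(A)$ and $a \in A$. The element $a$ is the hyperbolic part in the Jordan decomposition of $\phi$. It therefore commutes with every matrix that commutes with $\phi$, and in particular with $J$. Then $\Int a = 1$, so $a = 1$.
\end{Pf}

\subsection{Proof of theorem \ref{thm.rigidity}}

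We may assume $\Phi \subset Z_K(A)$. The pullback by $\delta$ of the $K$-invariant metric on $\X$ is then $\Pi$-invariant. It is complete, since $M$ is compact. Thus $\delta$ is a covering map, and it identifies $\tM$ with $\widetilde{\X}$ and $M$ with $\Pi\backslash\widetilde{\X}$.

The Killing fields of $M$ are the $\Pi$-invariant Killing fields of $\widetilde{\X}$, and they are complete. So the Lie algebra of $\Aut M$ is that of $J$, the centralizer of $\Phi$ in $\g$. In particular, every element of $J^0$ is the image under $\rho$ of a lift of an element of $(\Aut M)^0$.

Because $\Phi \subset K$, the group $J$ is stable under the Cartan involution, and $J = (J \cap K)J^0$. Each $f \in \Aut' M$ is therefore congruent modulo $(\Aut M)^0$ to an automorphism having a lift in $\rho^{-1}(K)$. All lifts of such an automorphism lie in $\rho^{-1}(K)$. By fact \ref{fact.compact}, these automorphisms form a relatively compact set. Hence $\Aut' M$ meets finitely many components of $\Aut M$. As it has finite index, $\Aut M$ has finitely many components. $\diamondsuit$

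\section{General degree bound: proof of theorem \ref{thm.nilpotent}}
\label{sec.nilpotent}

As in \cite[sec 3]{fm}, the point is that too large a degree forces a central element of the group into a stabilizer. The matrix calculations of that paper are replaced by an application of the Jacobson--Morozov theorem. Regularity is not needed.

For a Lie algebra $\lieu$, put $\lieu_0 = \lieu$ and $\lieu_k = [\lieu,\lieu_{k-1}]$. The degree of nilpotence is the least $k$ with $\lieu_k = 0$. Let $\ell$ be the greatest height of a restricted root of $\g$. The algebra $\lien$ is generated by the simple root spaces, so $\lien_k$ is the sum of the root spaces of height greater than $k$. Thus $n(P) \geq d(N) = \ell$, and it suffices to prove $d(L) \leq \ell$.

We will use the following standard fact twice. If $Q$ is a parabolic subgroup containing $AN$, then every subalgebra of its Lie algebra consisting of nilpotent elements of $\g$ is conjugate under $Q$ into $\lien$.

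\subsection{A lemma on nilpotent subalgebras of $\g$}

\begin{lmm}
\label{lmm.jm}
Let $\lieu \subset \g$ be a subalgebra of nilpotent elements, and let $T \in \lieu_{\ell-1}$ and $Y \in \g$. If $Z = [T,Y]$ commutes with $\lieu$ and with $Y$, then $Z = 0$.
\end{lmm}

\begin{Pf}
Suppose $Z \neq 0$. Projecting to a simple ideal, we may assume $\g$ is simple, with all roots of height at most $\ell$. Then $\lien_{\ell-1}$ lies in the root space $\g_\theta$ of the highest root $\theta$.

Since $Z$ commutes with $T$, every power
$$ (\ad Z)^k = [\ad T,\ (\ad Y)(\ad Z)^{k-1}] $$
has trace zero. So $Z$ is nilpotent, and it belongs to an $\mathfrak{sl}_2$-triple $(Z,E',Z^-)$. Let $\g^j$ be the sum of the eigenspaces of $\ad E'$ with eigenvalue at least $j$. Then $\g^0$ is the Lie algebra of a parabolic subgroup $Q$ preserving each $\g^j$. It contains the centralizer of $Z$, and hence $\lieu$ and $Y$.

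After a conjugation, $E'$ is a dominant element of $\liea$. The largest eigenvalue of $\ad E'$ is then $\theta(E') \geq 2$, so $\g_\theta \subset \g^2$. An element of $Q$ conjugates $\lieu$ into $\lien$, and $T$ into $\g_\theta$. Therefore $T \in \g^2$.

The component of $Y$ of eigenvalue zero commutes with $Z$ and $E'$, and so with $Z^-$. It follows that $[Y,Z^-] \in \g^{-1}$. The spaces $\g^2$ and $\g^{-1}$ are orthogonal for the Killing form, so
$$ \langle Z,Z^- \rangle = \langle T,[Y,Z^-] \rangle = 0. $$
But $\langle Z,Z^- \rangle = \frac12 \langle E',E' \rangle > 0$, a contradiction.
\end{Pf}

\subsection{End of the proof}

Enlarging the structure group, we may assume that $P$ is the full normalizer of $\p$ in $\Aut \g$, which is Zariski closed. Let $\mathfrak{l}$ be the Lie algebra of $L$, viewed as an algebra of vector fields on $B$. Each $b \in B$ gives a linear injection
$$ \mathfrak{l} \to \g, \qquad X \mapsto X^b = \omega_b(X). $$
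If $X$ and $X'$ commute and $X^b \in \p$, then $X^b$ and $(X')^b$ commute, because the curvature form vanishes on vertical vectors (see \cite[sec 3]{fm}).

The group $L$ is amenable, so it preserves a finite measure on $M$. The group $\Ad L$ is connected and unipotent. In this situation, the embedding theorem \cite[thm 4.1]{bfm} provides $b \in B$ and an algebraic subgroup $\check S < P$ preserving $\mathfrak{l}^b$, such that the induced algebraic homomorphism $\check S \to \GL(\mathfrak{l})$ has image $\Ad L$.

Let $\lieu$ be the Lie algebra of the unipotent radical of $\check S$. A reductive group has no nontrivial unipotent quotient, so $\lieu$ maps onto $\ad \mathfrak{l}$. Consequently,
\begin{equation}
\label{eq.series}
[\lieu_k,\mathfrak{l}^b] = (\mathfrak{l}_{k+1})^b \qquad \mbox{for all} \ k \geq 0.
\end{equation}
Moving $b$ in its fiber, we may assume $\lieu \subset \lien$. Then $\lieu_\ell = 0$, so $\mathfrak{l}_{\ell+1} = 0$, and $\mathfrak{l}_\ell$ is central in $\mathfrak{l}$.

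Let $T \in \lieu_{\ell-1}$ and $Y \in \mathfrak{l}^b$, and put $Z = [T,Y]$. By (\ref{eq.series}), $Z = X^b$ for a central element $X$ of $\mathfrak{l}$. Since $\lieu$ acts on $\mathfrak{l}$ by inner derivations, $[\lieu,Z] = 0$. Next, $T$ lies in root spaces of height $\ell$, and all roots have height at least $-\ell$, so $Z \in \p$. Because $X$ is central, $Z$ then commutes with all of $\mathfrak{l}^b$, and in particular with $Y$.

Lemma \ref{lmm.jm} gives $Z = 0$. By (\ref{eq.series}), $\mathfrak{l}_\ell = 0$; that is, $d(L) \leq \ell$. $\diamondsuit$

\end{document}
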